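\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tL}{\tilde{\Lambda}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\lsp}{\operatorname{span}}

\DeclareMathOperator{\KP}{KP}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title[Rigidity of Kumjian-Pask algebras]{Rigidity of Kumjian-Pask algebras\\ of lattices in products of trees}
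\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{16S88, 16D90, 20E08, 37B51}
\keywords{Kumjian-Pask algebra, higher-rank graph, Morita equivalence, lattice in a product of trees, rigidity}

\begin{document}

\begin{abstract}
A lattice in a product of $k\geq 2$ trees has a finite $k$-graph whose Kumjian-Pask algebra is the algebraic crossed product of the boundary action. We prove that in characteristic zero this ring determines the lattice, for a class of irreducible lattices which includes the arithmetic lattices of Mozes and the virtually simple groups of Burger and Mozes. Two such rings are Morita equivalent if and only if the lattices are conjugate. The equivalence is not assumed to preserve a grading, a diagonal or an involution. Moreover, every primitive finite higher-rank graph with a Morita equivalent Kumjian-Pask algebra has rank $k$ and, after a change of coordinates, the same two-sided shift. The proof computes the derivations, uses $p$-curvature to show that Morita equivalences are automatically graded, and then recovers the diagonal from the geometry of the trees.
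\end{abstract}

\maketitle

\section{Introduction}

Higher-rank graphs were invented by Kumjian and Pask \cite{KP} to model the $C^*$-algebras which Robertson and Steger \cite{RS} had built from groups acting on boundaries of buildings. The Kumjian-Pask algebra $\KP_K(\Lambda)$ of a $k$-graph $\Lambda$ over a field $K$ is the algebraic counterpart. It was defined in \cite{ACaHR}, and for graphs with sources in \cite{CFaH,CP}. Clark, Flynn and an Huef \cite{CFaH} read off its simplicity and its graded ideals from $\Lambda$, and show that removing the sources of $\Lambda$ does not change its Morita class. The question in the other direction is how much of $\Lambda$ can be recovered from the ring $\KP_K(\Lambda)$.

One might expect very little. The Robertson-Steger $C^*$-algebras are classified by their $K$-theory, and the Morita class of a purely infinite simple Leavitt path algebra of a finite graph is determined by an abelian group and a sign \cite{ALPS}. Ara and Corti\~nas \cite{AC} showed that the algebras see more than $K$-theory, since Hochschild homology counts the factors in a tensor product of Leavitt path algebras. But the theorems which reconstruct the underlying dynamics assume more than a ring isomorphism. Those of \cite{ABHS,CR,St} assume that the diagonal subalgebra is preserved. Bilich and Dor-On \cite{BD} dispense with the diagonal in rank one, but they start from a graded Morita equivalence.

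Here we show that in higher rank the ring alone can determine everything, and that this happens for examples of the kind which motivated the subject. Let $\Gamma$ be a group which acts simply transitively on the vertices of a product $T$ of $k\geq2$ trees, and which is strongly irreducible in the sense of Definition~\ref{def-si}. It has a finite $k$-graph $\Lambda_\Gamma$, and $\KP_K(\Lambda_\Gamma)$ is the crossed product $C(\partial T,K)\rtimes\Gamma$; the $C^*$-completions for $k=2$ were studied in \cite{KR}. Suppose that $K$ has characteristic zero. We prove that \emph{$\KP_K(\Lambda_\Gamma)$ and $\KP_K(\Lambda_{\Gamma'})$ are Morita equivalent rings if and only if $\Gamma$ and $\Gamma'$ are conjugate by an isomorphism of the products of trees} (Theorem~\ref{thm-main}). This solves the isomorphism problem for these algebras. We also prove that any primitive finite higher-rank graph whose algebra is Morita equivalent to $\KP_K(\Lambda_\Gamma)$ has the same rank and the same two-sided shift as $\Lambda_\Gamma$, up to a change of coordinates (Theorem~\ref{thm-super}).

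The proof has four steps. First, every derivation of $\KP_K(\Lambda_\Gamma)$ is a gauge derivation plus an inner one (see \S\ref{sec-der}). This is an algebraic version of the higher-rank cocycle rigidity of Katok and Spatzier \cite{KS}; in rank one there are many more derivations \cite{Lop}. Second, over a number field this infinitesimal statement forces every Morita equivalence to be graded (see \S\ref{sec-graded}). That step does not involve lattices. It combines $p$-curvature \cite{Katz} with an integrality argument in the style of the Chudnovskys \cite{CC}. Third, the diagonal is characterised in terms of the shift endomorphisms (see \S\ref{sec-diag}). Fourth, we obtain a conjugacy of shifts and lift it to the trees (see \S\ref{sec-rigid}). Locating the diagonal and then untwisting a cocycle is the strategy of $W^*$-superrigidity \cite{PV}, though the methods are different. The first two steps use characteristic zero, and we do not know whether the theorems hold in positive characteristic.

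\section{Preliminaries}

We follow the conventions of \cite{CFaH}. All our $k$-graphs are row-finite, have finitely many vertices and have no sources. We write $\one=(1,\dots,1)$, and call the paths of degree $e_i$ the edges of \emph{colour} $i$. A $k$-graph $\Lambda$ is \emph{primitive} if it is strongly connected and the degrees of its closed paths generate $\Z^k$. In a strongly connected graph every vertex lies on a closed path of degree at least $\one$. So in a primitive graph the closed paths of degree at least $\one$ suffice to generate $\Z^k$.

Let $G_\Lambda=\{(x,m-n,y):x,y\in\Lambda^\infty,\ \sigma^mx=\sigma^ny\}$ be the path groupoid. For a commutative ring $R$ we identify $\KP_R(\Lambda)$ with the convolution algebra of locally constant, compactly supported functions $G_\Lambda\to R$ \cite[Proposition~5.4]{CP}. Then $s_\mu s_{\nu^*}$ is the indicator function of $\{(\mu z,d(\mu)-d(\nu),\nu z)\}$. Suppose that $\Lambda$ is strongly connected. If $\Lambda$ is aperiodic, then $\KP_R(\Lambda)$ has centre $R$ \cite{BaH}. If $R$ is a field, then $\KP_R(\Lambda)$ is simple if and only if $\Lambda$ is aperiodic \cite[Theorem~6.1]{ACaHR}.

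Let $K$ be a field and $A=\KP_K(\Lambda)$, with $\Lambda$ strongly connected. For $n\in\N^k$ put
\[
E_n=\lsp\{s_\lambda:\lambda\in\Lambda^n\}\quad\text{and}\quad E_n^*=\lsp\{s_{\lambda^*}:\lambda\in\Lambda^n\}.
\]
Then $E_mE_n=E_{m+n}$, $E_n^*E_n=E_0$ and $1\in E_nE_n^*$. The homogeneous component $A_n$ is the directed union of the finite-dimensional spaces $E_{p+n}E_p^*$. In particular, $A$ is strongly graded and $A_0$ is the union of the semisimple algebras $E_pE_p^*$. For $c\in K^k$, the \emph{gauge derivation} $\delta_c$ is multiplication by $c\cdot n$ on $A_n$.

A \emph{trace} is a linear functional which vanishes on commutators.

\begin{lemma}\label{lem-trace}
If $\lambda$ is a closed path of degree $n\geq\one$, then $A$ has a nonzero trace which vanishes on $A_m$ for all $m\neq n$.
\end{lemma}

\begin{proof}
Put $t(a)=\sum a(x,n,x)$, summing over the elements of $G_\Lambda$ of this form. The support of $s_\mu s_{\nu^*}$ contains at most one of them: if $\mu z=\nu z$ and $d(\mu)=d(\nu)+n$, then $\mu=\nu\rho$ and $z=\rho\rho\cdots$. So the sum is finite, and $t(s_\lambda)=1$. A product $gh$ has the form $(x,n,x)$ if and only if $hg$ does, so $t$ is a trace.
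\end{proof}

We will also use that a full corner $eMe$ of a finitely generated unital algebra $M$ is finitely generated. Indeed, if $1=\sum_iu_ieu_i'$ and $S$ generates $M$, then $eMe$ is generated by the elements $eu_ie$, $eu_i'e$ and $eu_i'au_je$ with $a\in S$. The same set generates after any extension of the coefficient ring.

\subsection*{The two-sided shift}
Let $A^\circ=\bigoplus_vp_vAp_v$ be the commutant of $E_0$. For $n\in\N^k$, the formula
\[
\Phi^n(a)=\sum_{\lambda\in\Lambda^n}s_\lambda as_{\lambda^*}
\]
defines an injective unital endomorphism of $A^\circ$. We have $\Phi^m\Phi^n=\Phi^{m+n}$ and
\begin{equation}\label{eq-Phi}
\Phi^n(a)s_\lambda=s_\lambda a,\qquad s_{\lambda^*}\Phi^n(a)=as_{\lambda^*}\qquad(\lambda\in\Lambda^n).
\end{equation}
We write $\Phi_i=\Phi^{e_i}$ and $A^+=A^\circ\cap A_0$. Let $\Aa$ be the direct limit of $A^+$ under $\Phi^{\one}$. Then $\Phi$ extends to an action of $\Z^k$ on $\Aa$.

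The \emph{diagonal} $\lsp\{s_\mu s_{\mu^*}\}\subseteq A^+$ is the algebra $C(\Lambda^\infty,K)$ of locally constant functions, and $\Phi^n$ acts on it by composition with $\sigma^n$. Its direct limit $\Dd\subseteq\Aa$ is therefore $C(\Delta_\Lambda,K)$, where $\Delta_\Lambda=\varprojlim(\Lambda^\infty,\sigma^{\one})$ is the space of two-sided infinite paths. We call $\Delta_\Lambda$, with its action $\sigma$ of $\Z^k$, the \emph{two-sided shift} of $\Lambda$. An element of $E_pE_p^*$ which commutes with the diagonal lies in the diagonal, so $\Dd$ is maximal commutative in $\Aa$.

\section{The $k$-graph of a lattice}\label{sec-lattice}

Throughout this section, $k\geq2$ and $T=T_1\times\dots\times T_k$, where $T_i$ is a regular tree of finite valency $q_i+1\geq3$. A \emph{segment} in $T_i$ is an isometric map from a finite interval of integers to the vertices of $T_i$.

\begin{defn}\label{def-si}
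A subgroup $\Gamma$ of $\prod_i\Aut(T_i)$ is a \emph{strongly irreducible lattice} if it acts simply transitively on the vertices of $T$ and, for each $i$,
\begin{enumerate}
\item[(L1)] $\Gamma$ acts faithfully on $T_i$, and
\item[(L2)] $\Gamma$ acts transitively on the tuples $(\lambda_j)_{j\neq i}$, where $\lambda_j$ is a segment in $T_j$ with a prescribed domain.
\end{enumerate}
\end{defn}

\begin{ex}
Let $p_1,\dots,p_k$ be distinct primes congruent to $1$ modulo $4$. Consider the integer quaternions $x\equiv1\pmod 2$ whose norm is a product of powers of the $p_i$. Modulo scalars they form a group $\Gamma$, which embeds in each $\mathrm{PGL}_2(\Q_{p_i})$ and acts simply transitively on the vertices of the product of the Bruhat-Tits trees; see \cite{Mozes} for $k=2$ and \cite{JL} in general. By strong approximation, the closure of $\Gamma$ in $\prod_{j\neq i}\mathrm{PGL}_2(\Q_{p_j})$ contains $\prod_{j\neq i}\mathrm{PSL}_2(\Q_{p_j})$. Since $\mathrm{SL}_2(\Z_p)$ is transitive on each sphere about its fixed vertex, (L2) holds.
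\end{ex}

\begin{ex}
Let $k=2$, and let $\Gamma$ act simply transitively on vertices. Suppose that the closures of its projections are the universal groups of \cite{BM1} for alternating groups of degree at least $6$. These closures are transitive on segments of each length, which gives (L2). They have no nontrivial discrete normal subgroups, which gives (L1). This class contains the finitely presented virtually simple groups of \cite[\S6]{BM2}.
\end{ex}

Fix a strongly irreducible lattice $\Gamma$. Let $\tL_i$ be the $1$-graph whose paths of degree $n$ are the segments $\lambda:\{-1,0,\dots,n\}\to T_i$, with
\[
r(\lambda)=(\lambda(-1),\lambda(0))\quad\text{and}\quad s(\lambda)=(\lambda(n-1),\lambda(n)).
\]
So the vertices of $\tL_i$ are the directed edges of $T_i$. The group $\Gamma$ acts freely on the $k$-graph $\tL=\prod_i\tL_i$, and we define
\[
\Lambda=\Lambda_\Gamma:=\Gamma\backslash\tL .
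\]
Every vertex of $\Lambda$ is the range of $q_i$ edges of colour $i$, and is the source of $q_i$ such edges. Moreover, $\Lambda$ inherits the following property from the product $\tL$.
\begin{enumerate}
\item[(S)] Let $m\wedge n=0$. The map $\mu\nu'=\nu\mu'\mapsto(\mu,\nu)$ is a bijection from $\Lambda^{m+n}$ onto the pairs in $\Lambda^m\times\Lambda^n$ with a common range. The map $\mu\nu'=\nu\mu'\mapsto(\mu',\nu')$ is a bijection onto the pairs with a common source.
\end{enumerate}
In particular, $E_m^*E_n=E_nE_m^*$ when $m\wedge n=0$.

An element of $\tL^\infty$ is a tuple $\xi$ of geodesic rays $\xi_i:\{-1,0,1,\dots\}\to T_i$, and we write $[\xi]$ for its image in $\Lambda^\infty$. Similarly, $\Delta_\Lambda$ is the quotient by $\Gamma$ of the space of tuples of geodesic lines $\Z\to T_i$. Fix a vertex $o$ of $T$. Each infinite path has a unique lift with $\xi(-1)=o$, and taking the ends of this lift identifies $\Lambda^\infty$ with $\partial T:=\prod_i\partial T_i$ and $G_\Lambda$ with $\Gamma\ltimes\partial T$. Thus $\KP_K(\Lambda)\cong C(\partial T,K)\rtimes\Gamma$.

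The \emph{half-tree} of a directed edge $(u,v)$ is the set of vertices closer to $v$ than to $u$, and $v$ is its \emph{root}. For an automorphism $\gamma$ of a tree, let $\Min(\gamma)$ be the set of vertices $v$ at which the displacement $\dist(v,\gamma v)$ is least. It is the fixed subtree, an inverted edge, or an axis. The geodesic from $v$ to $\gamma v$ meets $\Min(\gamma)$, and the displacement of $v$ exceeds its minimum by $2\dist(v,\Min(\gamma))$. So the vertices which $\gamma$ moves by at most $C$ form a convex set.

\begin{lemma}\label{lem-move}
Let $\gamma\in\Gamma\setminus\{1\}$ and $C\geq 0$. Every half-tree of $T_i$ contains a half-tree all of whose vertices are moved by $\gamma$ by more than $C$.
\end{lemma}

\begin{proof}
Let $S$ be the set of vertices of $T_i$ moved by at most $C$. Suppose that $S$ contains a half-tree, and hence arbitrarily large balls. For $v\in S$, let $g_v\in\Gamma$ send $o$ to the vertex obtained from $o$ by replacing $o_i$ with $v$. The elements $g_v^{-1}\gamma g_v$ move $o$ a bounded distance, so there are only finitely many of them. One of them therefore has displacement at most $C$ on arbitrarily large balls about $o_i$, and so on all of $T_i$. Its set $\Min$ is convex and lies within bounded distance of every vertex, so it is $T_i$. This element thus acts trivially on $T_i$, contradicting (L1).

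So every half-tree $H$ contains a vertex $v\notin S$. At least two branches at $v$ lie in $H$, and by convexity at most one branch at $v$ meets $S$.
\end{proof}

\begin{lemma}\label{lem-conn}
Fix $i$ and a segment in each $T_j$ with $j\neq i$. Let $\Gamma_0$ be the subgroup of $\Gamma$ which fixes these segments. Then $\Gamma_0\backslash\tL_i$ is a finite, strongly connected graph.
\end{lemma}

\begin{proof}
The stabiliser of a vertex of $\prod_{j\neq i}T_j$ acts simply transitively on the vertices of $T_i$, and $\Gamma_0$ has finite index in such a stabiliser. So the quotient is finite, and each of its vertices emits and receives $q_i$ edges. Since $q_i\geq2$, two directed edges of $T_i$ with the same initial vertex have a common predecessor. Hence $\tL_i$ is connected as an undirected graph. A finite connected graph in which each vertex emits as many edges as it receives is strongly connected.
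\end{proof}

\begin{prop}\label{prop-prim}
The $k$-graph $\Lambda_\Gamma$ is primitive and aperiodic.
\end{prop}

\begin{proof}
It is strongly connected by the argument of Lemma~\ref{lem-conn}. Let $J$ be the group generated by the degrees of closed paths. There is a function $f:\Lambda^0\to\Z^k/J$ with $f(s(\lambda))=f(r(\lambda))+d(\lambda)$ for all $\lambda$. Lift $f$ to $\tL^0$. Two tuples of directed edges with the same initial vertex in $T$ are the sources of paths of degree $\one$ with a common range. So $f$ depends only on the initial vertex. It is $\Gamma$-invariant, and hence constant. Thus $J=\Z^k$.

By Lemma~\ref{lem-move}, every vertex of $\tL$ is the range of some $\xi$ such that each $\gamma\neq1$ has unbounded displacement along $\xi_1$. If $\sigma^m[\xi]=\sigma^n[\xi]$, then $\gamma\sigma^m\xi=\sigma^n\xi$ for some $\gamma$. This forces $\gamma=1$, and then $m=n$.
\end{proof}

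\section{Derivations}\label{sec-der}

Throughout this section, $\Gamma$ is a strongly irreducible lattice, $\Lambda=\Lambda_\Gamma$, $K$ is a field of characteristic zero and $A=\KP_K(\Lambda)$. Derivations are $K$-linear.

\begin{thm}\label{thm-der}
Every derivation of $A$ is the sum of a gauge derivation and an inner derivation.
\end{thm}

We use the averaging operators $\Psi_i(a)=q_i^{-1}\sum_{e\in\Lambda^{e_i}}s_{e^*}as_e$ on $A^\circ$. In terms of functions,
\begin{equation}\label{eq-Psi}
(\Psi_ia)(x,n,y)=q_i^{-1}\sum_{e\in\Lambda^{e_i}r(x)}a(ex,n,ey)\qquad(r(x)=r(y)).
\end{equation}
Define $\tau:A\to K$ by $\tau(s_\mu s_{\nu^*})=\delta_{\mu,\nu}|\Lambda^{d(\mu)}|^{-1}$; this is integration over the unit space. Then $\tau(1)=1$, and $\tau\Phi_i=\tau=\tau\Psi_i$ on $A^\circ$.

\begin{lemma}\label{lem-comm}
We have $\Psi_i\Phi_i=1$, and $\Psi_i\Phi_j=\Phi_j\Psi_i$ for $i\neq j$.
\end{lemma}

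\begin{proof}
The first identity follows from \eqref{eq-Phi}. For the second, let $e$ and $f$ be edges of colours $i$ and $j$ with a common range. By (S), $s_{e^*}s_f=s_{f'}s_{e'^*}$, where $ef'=fe'$. As $(e,f)$ varies, $(e',f')$ runs once through the pairs with a common source. So
\[
q_i\Psi_i\Phi_j(a)=\sum_{e',f'}s_{f'}s_{e'^*}as_{e'}s_{f'^*}=q_i\Phi_j\Psi_i(a).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem-fixed}
For each $i$, the operator $1-\Psi_i$ is bijective on $A^\circ\cap\ker\tau$.
\end{lemma}

\begin{proof}
The operator $\Psi_i$ preserves the finite-dimensional spaces $A^\circ\cap E_pE_{p'}^*$ with $p,p'\geq\one$. So it suffices to show that every fixed point $a$ of $\Psi_i$ is a scalar. We may assume that $K=\Q$ and that $a\in E_pE_{p'}^*$. By \eqref{eq-Psi}, the restrictions of $a$ to the unit space and to its complement are both fixed, and we treat them separately.

Suppose that $a\neq0$ vanishes on the unit space, and let $|a|$ be greatest at $(x,n,y)$. By \eqref{eq-Psi}, $a$ takes the same value at $(\lambda x,n,\lambda y)$ for every path $\lambda$ of colour $i$ with source $r(x)$. Hence $\sigma^p(\lambda x)=\sigma^{p'}(\lambda y)$. Lift $x$ and $y$ to $\xi$ and $\eta$ with a common range, and let $\gamma\in\Gamma$ satisfy $\gamma\sigma^p\xi=\sigma^{p'}\eta$. Since $\Gamma$ acts freely, the same $\gamma$ satisfies $\gamma\sigma^p(\tilde\lambda\xi)=\sigma^{p'}(\tilde\lambda\eta)$ for the lift $\tilde\lambda$ of each such $\lambda$. So $\gamma$ moves $\tilde\lambda_i(0)$ by at most $p_i+p_i'$. These vertices fill a half-tree, so $\gamma=1$ by Lemma~\ref{lem-move}. Geodesics in trees are unique, so $p=p'$ and $\xi=\eta$. Thus $(x,n,y)$ is a unit, a contradiction.

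Now suppose that $a$ is supported on the unit space. View it as a $\Gamma$-invariant function of the segments $\xi_j|_{[-1,p_j]}$. Since $a=\Psi_i^{p_i}a$, it depends on $\xi_i$ only through $r(\xi_i)$. Fix the segments with $j\neq i$. We obtain a function on the vertices of the graph of Lemma~\ref{lem-conn}, which at each vertex is the average of its values at the predecessors. By the maximum principle it is constant. So $a$ does not depend on $\xi_i$, and it is constant by (L2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-der}]
Let $\delta$ be a derivation. The algebra $E_0$ is a product of copies of $K$, so after subtracting an inner derivation we may assume that $\delta(E_0)=0$. Put $a_i=\sum_{e\in\Lambda^{e_i}}\delta(s_e)s_{e^*}\in A^\circ$. Then $\delta(s_e)=a_is_e$ and $\delta(s_{e^*})=-s_{e^*}a_i$ for $e$ of colour $i$, so the $a_i$ determine $\delta$. Applying $\delta$ to the two factorisations of each path of degree $e_i+e_j$ gives
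\begin{equation}\label{eq-cocycle}
(1-\Phi_j)a_i=(1-\Phi_i)a_j.
\end{equation}
The gauge derivation $\delta_c$ has $a_i=c_i$, and the inner derivation given by $b\in A^\circ$ has $a_i=(1-\Phi_i)b$.

Subtracting a gauge derivation, we may assume that $\tau(a_i)=0$ for all $i$. Let $j\geq2$, and apply $\Psi_1$ to \eqref{eq-cocycle} with $i=1$. By Lemma~\ref{lem-comm},
\[
(1-\Phi_j)\Psi_1a_1=-(1-\Psi_1)a_j .
\]
By Lemma~\ref{lem-fixed} we can define $b=-(1-\Psi_1)^{-1}\Psi_1a_1$, and then $a_j=(1-\Phi_j)b$ for all $j\geq2$. Subtracting the inner derivation given by $b$, we may assume that $a_j=0$ for $j\geq2$, and we still have $\tau(a_1)=0$. Now \eqref{eq-cocycle} gives $\Phi_2a_1=a_1$. Hence $\Psi_2a_1=a_1$, and $a_1=0$ by Lemma~\ref{lem-fixed}.
\end{proof}

\section{Morita equivalences are graded}\label{sec-graded}

Throughout this section, $K$ is a number field, $\Lambda$ is any primitive aperiodic $k$-graph, and $A=\KP_K(\Lambda)$. We assume that every derivation of $A$ is the sum of a gauge derivation and an inner derivation. Bimodules are $K$-linear.

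\begin{thm}\label{thm-graded}
Let $B$ be a unital $\Z^l$-graded $K$-algebra, and let $P$ be an invertible $A$--$B$ bimodule. Then there are a homomorphism $\omega:\Z^k\to\Z^l$ and a decomposition $P=\bigoplus_{n\in\Z^l}P_n$ such that
\begin{equation}\label{eq-graded}
A_mP_nB_{n'}\subseteq P_{\omega(m)+n+n'}.
\end{equation}
If $B$ is the Kumjian-Pask algebra of a primitive $l$-graph with its usual grading, then $\omega$ is surjective.
\end{thm}

We may assume that $P=A^Ne$ and $B=eM_N(A)e$ for a full idempotent $e\in M_N(A)$. For a trace $t$ on $A$, put $t^B(b)=t(\Tr b)$. By the Morita invariance of $A/[A,A]$, the map $t\mapsto t^B$ is a bijection onto the traces of $B$. Fix one coordinate of $\Z^l$, and let $\partial$ be the derivation of $B$ which multiplies a homogeneous element by that coordinate of its degree.

\begin{lemma}\label{lem-connection}
There are $c\in\Z^k$ and a linear map $\nabla:P\to P$ such that
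\begin{equation}\label{eq-Leibniz}
\nabla(a\xi b)=\delta_c(a)\xi b+a\nabla(\xi)b+a\xi\partial(b).
\end{equation}
It has the form $\nabla\xi=\delta_c(\xi)+\xi y$ with $y\in eM_N(A)$. For every trace $t$ on $A$ we have $t^B\circ\partial=(t\circ\delta_c)^B$.
\end{lemma}

\begin{proof}
Choose a finite dual basis $(\xi_j,f_j)$ for the right $B$-module $P$, and put $\nabla_0\xi=\sum_j\xi_j\partial(f_j(\xi))$. Then $\nabla_0(\xi b)=\nabla_0(\xi)b+\xi\partial(b)$. So $a\mapsto[\nabla_0,a]$ is a derivation of $\End_B(P)=A$. By assumption it equals $\delta_c+[a_0,\cdot\,]$ for some $c\in K^k$ and $a_0\in A$, and then $\nabla=\nabla_0-a_0$ satisfies \eqref{eq-Leibniz}.

The map $\nabla-\delta_c:P\to A^N$ is left $A$-linear, so it is right multiplication by some $y\in eM_N(A)$. Then \eqref{eq-Leibniz} gives $\partial(b)=e\delta_c(b)+by-yb$. Since $e\delta_c(e)e=0$, the formula for traces follows. Take $t$ as in Lemma~\ref{lem-trace}, for a closed path of degree $n\geq\one$. Then $t^B\neq0$ and $t^B\circ\partial=(c\cdot n)t^B$. Since $\partial$ is diagonalisable with integer eigenvalues, $c\cdot n\in\Z$. Such $n$ generate $\Z^k$, so $c\in\Z^k$.
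\end{proof}

The main point is to integrate $\nabla$ to a grading.

\begin{prop}\label{prop-finite}
For each $\xi\in P$, the vectors $\nabla^j\xi$ span a finite-dimensional space.
\end{prop}

\begin{proof}
Put $v=\xi\otimes\xi$ and $Q=\nabla\otimes1-1\otimes\nabla$. If the $\nabla^j\xi$ are linearly independent, then so are the $Q^jv$. So it suffices to show that the $Q^jv$ span a finite-dimensional space. We regard elements of $A^N\otimes_K A^N$ as functions on $Y=(G_\Lambda\times\{1,\dots,N\})^2$. Each takes finitely many values.

\emph{Divisibility.} Let $\Oo_K$ be the ring of integers of $K$. Choose an integer $z\geq1$ such that $zy$ and $zv$ take values in $\Oo_K$, and such that the following hold over $\Oo=\Oo_K[1/z]$. The entries of $\xi$ lie in $A_\Oo=\KP_\Oo(\Lambda)$, the matrix $e$ is a full idempotent of $M_N(A_\Oo)$, and $B_\Oo=eM_N(A_\Oo)e$ is generated by homogeneous elements of $B$. The last condition can be arranged because $B_\Oo$ is finitely generated. Then $\nabla$ preserves $P_\Oo=A_\Oo^Ne$ and $\partial$ preserves $B_\Oo$.

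Let $\ell$ be a prime which does not divide $z$. Modulo $\ell$, the maps $\delta_c^\ell-\delta_c$ and $\partial^\ell-\partial$ are derivations which vanish on generators, so they are zero. Hence $\nabla^\ell-\nabla$ is a bimodule endomorphism of the invertible bimodule $P_\Oo/\ell P_\Oo$. It is therefore multiplication by a central element of $\KP_{\Oo/\ell\Oo}(\Lambda)$, that is, by a scalar. This scalar cancels in $Q^\ell-Q$, so $Q^\ell\equiv Q$ modulo $\ell$ on $P_\Oo\otimes_\Oo P_\Oo$. Thus any product of $\ell$ consecutive operators $Q-i$ is divisible by $\ell$. It follows that
\begin{equation}\label{eq-div}
Q(Q-1)\cdots(Q-j+1)v\ \text{ takes values in }N_j\Oo,\quad\text{where }N_j=\prod_{\ell\nmid z}\ell^{\lfloor j/\ell\rfloor}.
\end{equation}
By Legendre's formula,
\[
\log\frac{j!}{N_j}\leq j\sum_{\ell\mid z}\frac{\log\ell}{\ell-1}+j\sum_\ell\frac{\log\ell}{\ell(\ell-1)} .
\]
So $N_j\geq j!/C_1^j$ for a constant $C_1$.

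\emph{Size.} Let $\|\cdot\|$ be the supremum norm on $Y$, maximised over all embeddings of $K$ in $\C$. Write $Q=Q_0+Q_1$, where $Q_0=\delta_c\otimes1-1\otimes\delta_c$ and $Q_1$ comes from right multiplication by $y$. The operator $Q_0$ is multiplication by an integer-valued function $w$ on $Y$. Right multiplication by a monomial $s_\mu s_{\nu^*}$ is a partial translation of $G_\Lambda$, so it does not increase the norm. Hence there is a constant $C_2$ such that $\|Q_1\|\leq C_2$, and such that applying $Q_1$ increases the maximum of $|w|$ on the support by at most $C_2$. We may also assume that $\|v\|\leq C_2$ and that $|w|\leq C_2$ on the support of $v$. Expanding $(Q_0+Q_1)^j$ and grouping the words by the number $i$ of letters $Q_1$ gives
\[
\|Q^jv\|\leq C_2^{j+1}\sum_{i=0}^j\binom ji(i+1)^{j-i}.
\]
The sum is $j!$ times the $j$th Taylor coefficient of the entire function $\exp(X+Xe^X)$. So $\|Q^jv\|/j!$ decays faster than every exponential, and there is $j_0$ such that
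\begin{equation}\label{eq-small}
2z^{j+1}\|Q^jv\|<N_j\qquad(j\geq j_0).
\end{equation}

\emph{Conclusion.} Fix $u,u'\in Y$, and put $x_j=(Q^jv)(u)-(Q^jv)(u')$. Suppose that $j\geq j_0$ and that $x_i=0$ for all $i<j$. Then $x_j\in N_j\Oo$ by \eqref{eq-div}. Also $z^{j+1}x_j\in\Oo_K$, and $N_j$ is coprime to $z$. So $z^{j+1}x_j/N_j$ is an algebraic integer. By \eqref{eq-small} all its conjugates have absolute value less than $1$, so $x_j=0$.

By induction, if $x_i=0$ for all $i<j_0$, then $x_j=0$ for all $j$. So every $Q^jv$ is constant on the level sets of $(v,Qv,\dots,Q^{j_0-1}v)$. There are only finitely many of these sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-graded}]
Extend scalars to an algebraic closure of $K$; the algebra $A$ remains central simple. By Proposition~\ref{prop-finite}, $P$ is the direct sum of the generalised eigenspaces of $\nabla$. By \eqref{eq-Leibniz}, homogeneous elements of $A$ and $B$ shift the eigenvalues by integers and commute with the locally nilpotent part of $\nabla$. That part is therefore a scalar, and so it is zero. Since $P$ is a simple bimodule, the eigenvalues lie in a single coset $\theta+\Z$. The Galois conjugates of $\theta$ are eigenvalues, so their average differs from $\theta$ by a rational number. Hence $\theta\in K$. Replacing $\nabla$ by $\nabla-\theta$, we may assume that $\nabla$ is diagonalisable over $K$ with integer eigenvalues.

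Doing this for each coordinate of $\Z^l$ gives operators $\nabla_1,\dots,\nabla_l$ and vectors $c_1,\dots,c_l\in\Z^k$. Each commutator $[\nabla_i,\nabla_j]$ is a bimodule endomorphism, and hence a scalar. If $\nabla_j\xi=n\xi$, then $[\nabla_i,\nabla_j]\xi=(n-\nabla_j)\nabla_i\xi$ has no component in the $n$-eigenspace of $\nabla_j$. So the scalar is zero. The joint eigenspaces $P_n$ satisfy \eqref{eq-graded} with $\omega(m)=(c_j\cdot m)_j$.

Finally, let $B$ be the algebra of a primitive $l$-graph, and let $n\geq\one$ be the degree of a closed path in it. Write the trace of Lemma~\ref{lem-trace} as $t^B$. By Lemma~\ref{lem-connection}, $t\circ\delta_{c_j}=n_jt$ for all $j$. Since $t$ is nonzero on some $A_m$, we get $\omega(m)=n$. Such $n$ generate $\Z^l$.
\end{proof}

\section{Recovering the diagonal}\label{sec-diag}

Throughout this section, $\Gamma$ is a strongly irreducible lattice, $\Lambda=\Lambda_\Gamma$ and $A=\KP_K(\Lambda)$ for a field $K$.

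\begin{thm}\label{thm-diag}
An element of $\Aa$ lies in $\Dd$ if and only if it commutes with all of its translates under $\Phi$. In particular, $\Dd$ contains every commutative $\Phi$-invariant subalgebra of $\Aa$.
\end{thm}

We first describe $A^+$ in terms of $\Gamma$. For $\xi\in\tL^\infty$ and $\gamma\in\Gamma$, there is at most one $\eta\in\tL^\infty$ such that $r(\eta)=r(\xi)$ and $\eta_i(n)=\gamma\xi_i(n)$ for all $i$ and all large $n$. When it exists, we denote it by $\gamma\star\xi$. Every element $(x,0,[\xi])$ of $G_\Lambda$ with $r(x)=r([\xi])$ has $x=[\gamma\star\xi]$ for a unique $\gamma$, and it is a unit exactly when $\gamma=1$. For $a\in A^+$ put $a_\gamma(\xi)=a([\gamma\star\xi],0,[\xi])$, or $0$ if $\gamma\star\xi$ does not exist. Then
\begin{gather*}
(ab)_\gamma(\xi)=\sum_{\alpha\beta=\gamma}a_\alpha(\beta\star\xi)b_\beta(\xi),\\
(\Phi^ma)_\gamma(\xi)=a_\gamma(\sigma^m\xi),\qquad a_{g\gamma g^{-1}}(g\xi)=a_\gamma(\xi).
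\end{gather*}
Suppose that $a\in E_pE_p^*$, and put $C=2\max_ip_i$. Then $a_\gamma(\xi)$ depends only on $\gamma$ and the segments $\xi_i|_{[-1,p_i]}$. If $(\Phi^ma)_\gamma(\xi)\neq0$, then for each $i$ the ray $(\gamma\star\xi)_i$ agrees with $\xi_i$ up to time $m_i$, and with $\gamma\xi_i$ from time $m_i+p_i-1$ onwards. Consequently,
\begin{equation}\label{eq-supp}
(\Phi^ma)_\gamma(\xi)\neq0\ \text{ implies that $\gamma$ moves each $\xi_i(m_i)$ by at most $C$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-diag}]
The algebra $\Dd$ is commutative and invariant. For the converse, it suffices to take $a\in A^+\cap E_pE_p^*$ outside the diagonal and to find two translates of $a$ which do not commute. Choose $\alpha\neq1$ and $\zeta$ with $a_\alpha(\zeta)\neq0$.

By Lemma~\ref{lem-move}, we can change $\zeta_1$ after time $p_1$, extend it to a geodesic line, and find $L>p_1$ with the following property. The element $\alpha$ moves $\zeta_1(L)$, and every vertex of the half-tree $H$ of the edge $(\zeta_1(1-L),\zeta_1(-L))$, by more than $C$.

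Put $N=2L$ and $b=\Phi_1^N(a)$. We construct $\xi\in\tL^\infty$ as follows. Put $\xi_1(n)=\zeta_1(n-N)$ and $\xi_j=\zeta_j$ for $j\geq3$. Let $\xi_2$ agree with $\zeta_2$ up to time $p_2$; its continuation will be chosen below. For any continuation, $b_\alpha(\xi)=a_\alpha(\zeta)\neq0$. Put $\eta=\alpha\star\xi$. The rays $\eta_j$ with $j\neq2$ do not depend on the continuation, and $\eta_1$ agrees with $\xi_1$ up to time $N$.

Let $F$ be the finite set of elements of $\Gamma$ which move each $\xi_i(0)$ by at most $2N+C$. By \eqref{eq-supp}, $F$ contains every $\alpha'$ such that $b_{\alpha'}(\xi')\neq0$ for some $\xi'$ with $r(\xi')=r(\xi)$. By repeated use of Lemma~\ref{lem-move}, the half-tree of the edge $(\zeta_2(p_2-1),\zeta_2(p_2))$ contains a half-tree $H_2$ such that
\begin{equation}\label{eq-sep}
\dist(\alpha'u,\alpha u)>2C\qquad\text{for all }u\in H_2\text{ and }\alpha'\in F\setminus\{\alpha\}.
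\end{equation}
By (L2), there is $g\in\Gamma$ such that $g\zeta_1=\eta_1$ on $[-1,L]$ and $g\zeta_j=\eta_j$ on $[-1,p_j]$ for $j\geq3$. By Lemma~\ref{lem-conn}, we can multiply $g$ by an element fixing these segments of $\eta$, so that the ray $g\zeta_2$ lies in $\alpha H_2$ and points away from its root. We can therefore continue $\xi_2$ so that, for some $M>p_2$,
\[
\xi_2(M)\in H_2\quad\text{and}\quad\eta_2(M+n)=\alpha\xi_2(M+n)=g\zeta_2(n)\quad(n\geq-1).
\]
Put $b'=\Phi_2^M(a)$, $\beta=g\alpha g^{-1}$, $\gamma=\beta\alpha$ and $u=\xi_2(M)$. Then $b'_\beta(\eta)=a_\alpha(\zeta)\neq0$, and $\beta$ moves $\xi_1(L)=g\zeta_1(L)$ by more than $C$. We compare the coefficients of $b'b$ and $bb'$ at $\gamma$ and $\xi$.

Consider a nonzero term $b'_{\beta'}(\alpha'\star\xi)b_{\alpha'}(\xi)$ of $(b'b)_\gamma(\xi)$, where $\beta'\alpha'=\gamma$. Then $\alpha'\in F$, and $\beta'$ moves $(\alpha'\star\xi)_2(M)=\alpha'u$ by at most $C$. So $\dist(\gamma u,\alpha'u)\leq C$. This applies in particular to $\alpha'=\alpha$, and so \eqref{eq-sep} shows that there is no other nonzero term. Hence $(b'b)_\gamma(\xi)=a_\alpha(\zeta)^2\neq0$.

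Now suppose that $b_{\alpha'}(\beta'\star\xi)b'_{\beta'}(\xi)$ is a nonzero term of $(bb')_\gamma(\xi)$, where $\alpha'\beta'=\gamma$. Then $\alpha'\in F$ and $\dist(\gamma u,\alpha'u)=\dist(\beta'u,u)\leq C$. By \eqref{eq-sep} again, $\alpha'=\alpha$, and so $\beta'=\alpha^{-1}\beta\alpha$. By \eqref{eq-supp}, both $\beta$ and $\beta'$ move $\xi_1(0)$ by at most $C$. So $\beta$ moves both $\xi_1(0)$ and $\alpha\xi_1(0)$ by at most $C$, and by convexity the same holds on the geodesic between them.

This geodesic starts in $H$ and meets $\Min(\alpha)$. Since $\alpha$ moves $\zeta_1(0)$ by at most $C$, the set $\Min(\alpha)$ is disjoint from $H$. So the geodesic passes through the root $\zeta_1(-L)=\xi_1(L)$ of $H$. But $\beta$ moves $\xi_1(L)$ by more than $C$, a contradiction. Thus $(bb')_\gamma(\xi)=0$, and $bb'\neq b'b$.
\end{proof}

\section{The rigidity theorems}\label{sec-rigid}

Throughout this section, $K$ is a field of characteristic zero, $\Gamma$ is a strongly irreducible lattice acting on a product $T$ of $k$ trees, and $\Lambda=\Lambda_\Gamma$.

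\begin{thm}\label{thm-super}
Let $\Sigma$ be a primitive $l$-graph such that the rings $\KP_K(\Sigma)$ and $\KP_K(\Lambda)$ are Morita equivalent. Then $l=k$, and there are $\omega\in\mathrm{GL}_k(\Z)$ and a homeomorphism $h:\Delta_\Lambda\to\Delta_\Sigma$ such that
\[
h\circ\sigma^n=\sigma^{\omega(n)}\circ h\qquad(n\in\Z^k).
\]
If $\Sigma$ is also the graph of a strongly irreducible lattice, then we can take $\omega$ to be a permutation of the coordinates.
\end{thm}

\begin{thm}\label{thm-main}
Let $\Gamma'$ be a strongly irreducible lattice acting on a product $T'$ of $l$ trees. The following are equivalent:
\begin{enumerate}
\item\label{it-a} the rings $\KP_K(\Lambda_\Gamma)$ and $\KP_K(\Lambda_{\Gamma'})$ are Morita equivalent;
\item\label{it-b} the $K$-algebras $\KP_K(\Lambda_\Gamma)$ and $\KP_K(\Lambda_{\Gamma'})$ are isomorphic;
\item\label{it-c} $l=k$, and $\Lambda_\Gamma\cong\Lambda_{\Gamma'}$ after a permutation of the colours;
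\item\label{it-d} $l=k$ and, after a permutation of the factors, there are isomorphisms $f_i:T_i\to T_i'$ whose product conjugates $\Gamma$ onto $\Gamma'$.
\end{enumerate}
\end{thm}

In the next two lemmas, $A=\KP_K(\Lambda)$ and $B=\KP_K(\Sigma)$ for a primitive $l$-graph $\Sigma$, and $P$ is an invertible $A$--$B$ bimodule which is graded as in \eqref{eq-graded}. We write $E'_n$, $\Phi'$, $B^+$, $\Bb$ and $\Dd'$ for the objects attached to $\Sigma$.

\begin{lemma}\label{lem-cone}
If $m\in\Z^k$ and $\omega(m)\geq0$, then $m\geq0$. In particular, $\omega$ is injective.
\end{lemma}

\begin{proof}
Write $m=m^+-m^-$ with $m^+\wedge m^-=0$, and put $n=\omega(m)$. Let $Z_+=E_{m^+}E_{m^-}^*$ and $Z_-=E_{m^-}E_{m^+}^*$. Since $B$ is strongly graded, there is a finite-dimensional $U\subseteq P_0$ with $UB=P$. For large $p$ we have $Z_+U\subseteq UE'_{p+n}E_p'^*$ and $Z_-U\subseteq UE'_pE_{p+n}'^*$. Since $n\geq0$, it follows that
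\[
Z_-^jZ_+^jU\subseteq UE'_pE_{p+jn}'^*E'_{p+jn}E_p'^*=UE'_pE_p'^*\qquad(j\geq1).
\]
An element of $A$ is determined by its action on $U$, so $\dim Z_-^jZ_+^j$ is bounded. By (S), $Z_\pm^j=E_{jm^\pm}E_{jm^\mp}^*$, and so $Z_-^jZ_+^j=E_{jm^-}E_{jm^-}^*$. The dimension of this space is unbounded unless $m^-=0$.
\end{proof}

The next lemma passes from a graded bimodule to the shifts; compare the rank-one theorem of \cite{BD}.

\begin{lemma}\label{lem-Theta}
Suppose that $\omega$ is bijective. Then there is an isomorphism $\Theta':\Bb\to\Aa$ such that $\Theta'\Phi'^{\omega(n)}=\Phi^n\Theta'$ for all $n\in\Z^k$.
\end{lemma}

\begin{proof}
Put $g_i=\omega^{-1}(e_i)$. By Lemma~\ref{lem-cone}, $g_i\in\N^k$, and $\sum_ig_i\geq\one$ because the $g_i$ form a basis. Regrade $P$ and $B$ by $\omega^{-1}$, so that $E_i':=E'_{e_i}$ has degree $g_i$.

Call a finite-dimensional homogeneous $E_0$--$E_0'$ subbimodule $U\subseteq P$ a \emph{frame} if multiplication $A\otimes_{E_0}U\to P$ is bijective. To see that frames exist, let $w\in\Sigma^0$. Since $A$ is strongly graded, $Pp_w$ is induced from a finitely generated projective $A_0$-module. That module is induced from the semisimple algebra $E_pE_p^*$ for all large $p$. So $Pp_w$ is a finite direct sum of graded modules $As_\mu s_{\mu^*}=As_{\mu^*}$ with $d(\mu)=p$. Using the same $p$ for all $w$, the generators $s_{\mu^*}$ of the summands span a frame.

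If $U$ is a frame, then so is $E_p^*U$, because $A\otimes_{E_0}E_p^*\cong A$. For large $p$ we have $UE_i'\subseteq E_{p+g_i}E_p^*U$ for all $i$. Replacing $U$ by $E_p^*U$, we may assume that $UE_i'\subseteq E_{g_i}U$. Since $1\in E_i'E_i'^*$, this gives
\begin{equation}\label{eq-frame}
E_{g_i}^*U\subseteq UE_i'^*.
\end{equation}

For $a\in A^+$, the map $x\otimes u\mapsto xau$ is a well-defined left $A$-linear endomorphism of $A\otimes_{E_0}U=P$. So there is a unique $\Theta(a)\in B$ such that
\[
u\Theta(a)=au\qquad(u\in U).
\]
It follows from uniqueness that $\Theta$ is a unital homomorphism $A^+\to B^+$. By \eqref{eq-Phi}, we have $x\Theta(\Phi^{g_i}a)=ax$ for $x\in E_{g_i}^*U$, and $x\Phi_i'(\Theta a)=ax$ for $x\in UE_i'^*$. Since $E_{g_i}^*U$ generates $P$ as a left module, \eqref{eq-frame} gives $\Theta\Phi^{g_i}=\Phi_i'\Theta$.

The same construction for the inverse bimodule $P^{-1}$ gives a frame $U'$ with $E_i'^*U'\subseteq U'E_{g_i}^*$. It also gives a homomorphism $\Theta':B^+\to A^+$ with $u'\Theta'(b)=bu'$ for $u'\in U'$, and $\Theta'\Phi_i'=\Phi^{g_i}\Theta'$.

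The product $UU'$ is a finite-dimensional homogeneous subspace of $PP^{-1}=A$. It generates $A$ as a left ideal, and $x\Theta'\Theta(a)=ax$ for $x\in UU'$. Choose $p$ and $p'$ with $UU'\subseteq E_pE_{p'}^*$. For $x\in E_p^*UU'\subseteq E_{p'}^*$ we obtain
\[
x\Theta'\Theta(\Phi^pa)=ax=x\Phi^{p'}(a).
\]
These $x$ generate $A$ as a left ideal, so $\Theta'\Theta\Phi^p=\Phi^{p'}$. There is a similar formula for $\Theta\Theta'$. Hence $\Theta$ and $\Theta'$ extend to equivariant homomorphisms between $\Aa$ and $\Bb$, and both composites are automorphisms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-super}]
By Proposition~\ref{prop-prim}, $\KP_K(\Lambda)$ is simple. So $\KP_K(\Sigma)$ is simple and $\Sigma$ is aperiodic. The Morita equivalence induces an automorphism of the common centre $K$. Both algebras are defined over $\Q$, so we can compose with an automorphism of the coefficients to make the equivalence $K$-linear. We then have an isomorphism $\psi$ of $\KP_K(\Sigma)$ onto a full corner $eM_N(\KP_K(\Lambda))e$.

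Both algebras are finitely generated. So there is a finitely generated $\Q$-subalgebra $R\subseteq K$ such that $e$ is a full idempotent of $M_N(\KP_R(\Lambda))$ and $\psi$ maps $\KP_R(\Sigma)$ onto the corresponding corner. Reduce modulo a maximal ideal of $R$. We obtain a nonzero surjection over a number field, and it is injective by simplicity. The conclusion does not involve $K$, so we may assume that $K$ is a number field.

By Theorems~\ref{thm-der} and~\ref{thm-graded}, the equivalence bimodule $P$ is graded and $\omega$ is surjective. By Lemma~\ref{lem-cone}, $\omega$ is bijective, so $l=k$. Let $\Theta'$ be the isomorphism of Lemma~\ref{lem-Theta}. Then $\Theta'(\Dd')$ is commutative and $\Phi$-invariant, so it lies in $\Dd$ by Theorem~\ref{thm-diag}. It is maximal commutative, so it equals $\Dd$. By Stone duality, this equivariant isomorphism $C(\Delta_\Sigma,K)\to C(\Delta_\Lambda,K)$ comes from a homeomorphism $h$ as required.

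If $\Sigma$ is the graph of a strongly irreducible lattice, then Lemma~\ref{lem-cone} also applies to $P^{-1}$. So $\omega(\N^k)=\N^k$, and $\omega$ permutes the coordinates.
\end{proof}

It remains to lift a conjugacy of shifts to the trees. We use the following case of a theorem of Culler and Morgan \cite[Theorem~3.7]{CM}. If a group acts minimally on two trees, with no invariant end or pair of ends, and the two translation length functions agree, then the trees are equivariantly isometric.

\begin{prop}\label{prop-lift}
Let $\Gamma'$ be a strongly irreducible lattice acting on $T'=\prod_{i=1}^kT_i'$, and put $\Lambda'=\Lambda_{\Gamma'}$. Suppose that $h:\Delta_\Lambda\to\Delta_{\Lambda'}$ is a homeomorphism which commutes with the shifts. Then there are isomorphisms $f_i:T_i\to T_i'$ whose product conjugates $\Gamma$ onto $\Gamma'$.
\end{prop}

\begin{proof}
For $R\geq0$, let $X_i^R$ be the $1$-graph whose paths of degree $n$ are the segments $[-R-1,R+n]\to T_i$. It is an iterated line graph of $X_i^0=\tL_i$, so it is connected as an undirected graph. Put $X^R=\prod_iX_i^R$. By uniform continuity, there is $R$ such that $h(x)(0,\one)$ depends only on $x(-R\one,R\one)$. So $h$ is induced by a $\Gamma$-invariant morphism of $k$-graphs $X^R\to\Lambda'$. We claim that this morphism lifts to the covering $\tL'$ of $\Lambda'$.

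Fix a tuple of lines $\xi$ in $T$ and a lift $\xi'$ of $h[\xi]$. Take their central vertices as base points in $X^R$ and $\tL'$. Undirected paths and squares lift uniquely, and the fundamental group of the cube complex $\prod_iX_i^R$ is generated by loops in the factors. So it suffices to show that each undirected loop $c$ in a factor $X_i^R$ has trivial monodromy $g'\in\Gamma'$.

Let $j\neq i$, and let $u$ be a path of colour $j$ whose range is the base point. Slide $c$ along $u$. The resulting loop lifts to an undirected path of colour $i$ from the source of the lift of $u$ to its translate by $g'$. Edges of colour $i$ do not change the $j$th coordinate in $\tL'$, so $g'$ fixes the $j$th coordinate of that source. Now let $\eta'$ be any tuple of lines sufficiently close to $\xi'$. Since $h^{-1}$ is continuous, $h^{-1}[\eta']$ has a lift $\eta$ with the same central vertex in $X^R$ as $\xi$. Taking for $u$ the paths of colour $j$ along $\eta$, we see that $g'$ fixes $\eta_j'(n)$ for all $n\geq0$. As $\eta'$ varies, these vertices cover a half-tree of $T_j'$. So $g'=1$ by Lemma~\ref{lem-move}, and the claim follows.

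Let $\tilde h:X^R\to\tL'$ be a lift. Its $i$th coordinate does not change along edges of the other colours, so $\tilde h$ is a product of morphisms $\tilde h_i:X_i^R\to\tL_i'$. Two lifts differ by an element of $\Gamma'$, so there is a homomorphism $\phi:\Gamma\to\Gamma'$ with $\tilde h\gamma=\phi(\gamma)\tilde h$. Each $\tilde h_i$ induces a $\phi$-equivariant map from the lines in $T_i$ to the lines in $T_i'$ which commutes with the shift. So if $\gamma$ translates a line of $T_i$ by $n>0$, then $\phi(\gamma)$ translates a line of $T_i'$ by $n$.

The same argument applied to $h^{-1}$ gives a homomorphism $\phi':\Gamma'\to\Gamma$ with the same property. The composite of the two lifts is induced by a morphism $X^{R'}\to\tL$ for some $R'$. This morphism lifts the same map to $\Lambda$ as the projection onto the central vertex, so the two differ by an element of $\Gamma$. Thus $\phi'\phi$ is inner, and similarly so is $\phi\phi'$. Hence $\phi$ is an isomorphism, and $\gamma$ and $\phi(\gamma)$ have the same translation length on $T_i$ and $T_i'$ for all $\gamma$ and $i$.

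By (L2), the actions on $T_i$ and $T_i'$ are transitive on directed edges. So they are minimal, and have no invariant end or pair of ends. The theorem of Culler and Morgan gives $\phi$-equivariant isometries $f_i:T_i\to T_i'$. They preserve vertices because the valencies are at least $3$, and their product conjugates $\Gamma$ onto $\Gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The implications $\eqref{it-d}\Rightarrow\eqref{it-c}\Rightarrow\eqref{it-b}\Rightarrow\eqref{it-a}$ follow from the definitions. Suppose that \eqref{it-a} holds. By Proposition~\ref{prop-prim} and Theorem~\ref{thm-super}, $l=k$ and the two-sided shifts are conjugate after a permutation of the factors of $T'$. Now \eqref{it-d} follows from Proposition~\ref{prop-lift}.
\end{proof}

\end{document}
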